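# Diameter, filling length and deterministic computation in finitely presented groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct a finitely presented group with linear isodiametric function, exponential filling length and doubly exponential Dehn function. Thus the Cohen–Gersten double exponential theorem is sharp, which answers questions of Gromov and Stallings. A second group separates free from based filling length, answering a question of Bridson and Riley. We then prove optimal Higman embedding theorems for diameter and for filling length; the latter was conjectured by Birget. In particular, a finitely generated group has word problem in EXPTIME if and only if it embeds in a finitely presented group with polynomial isodiametric function. Finally, we determine all isodiametric functions and all filling length functions of finitely presented groups.

## 1. Introduction

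Consider loops of length at most $n$ in the Cayley complex of a finite presentation. The Dehn function $\mathrm{Area}(n)$ and the isodiametric function $\mathrm{IDiam}(n)$ record the area and the intrinsic diameter needed to fill them by van Kampen diagrams. The filling length $\mathrm{FL}(n)$ records how long they must become during a based null-homotopy. Bridson and Riley [BR] introduced the variants $\mathrm{FFL}$, where the basepoint may move, and $\mathrm{FFFL}$, where the loop may also split.

Write $f\preceq g$ if $f(n)\le Cg(Cn+C)+Cn+C$ for some $C$, and $f\simeq g$ if $f\preceq g\preceq f$. For every finite presentation, $\mathrm{IDiam}\preceq\mathrm{FL}$ and
$$\mathrm{Area}(n)\le C^{\mathrm{FFFL}(n)},\qquad \mathrm{FFFL}(n)\le\mathrm{FFL}(n)\le\mathrm{FL}(n)\le C^{\mathrm{IDiam}(n)+n}. \tag{1}$$
See [Gr, GR, BR]. These inequalities refine the theorem of Cohen [Co] and Gersten [Ge] that area is at most doubly exponential in $\mathrm{IDiam}(n)+n$.

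Stallings asked whether a single exponential always suffices (see [GR, §5]). Gromov [Gr, §5C], who also credits Casson, asked whether $\mathrm{FL}\simeq\mathrm{IDiam}$ always holds. Frankel and Katz [FK] separated diameter from filling length for Riemannian discs, but their examples do not come from groups. To our knowledge both questions have remained open. We answer them negatively, with the largest gaps that (1) allows.

**Theorem A.** *There is a finitely presented group with*
$$\mathrm{IDiam}(n)\simeq n,\qquad \mathrm{FFFL}(n)\simeq\mathrm{FFL}(n)\simeq\mathrm{FL}(n)\simeq 2^n,\qquad \mathrm{Area}(n)\simeq 2^{2^n}.$$

Gromov's question is one of the two open problems in [BR]. That paper separates $\mathrm{FL}$ from $\mathrm{FFL}$ on a sequence of words, and its other problem asks whether the two functions can be inequivalent.

**Theorem B.** *The group*
$$J=\langle a,b,c,t,h\mid cbc^{-1}=b^2,\ hah^{-1}=bab^{-1},\ [t,a]=[h,b]=[h,c]=[h,t]=1\rangle$$
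*has $\mathrm{FFL}(n)\preceq n^2\log^2n$ and $\mathrm{FL}(n)\succeq\mathrm{IDiam}(n)\succeq 2^n$.*

Theorem A reflects a general principle: filling length measures deterministic space, whereas diameter measures the logarithm of deterministic time. A *machine* means a deterministic Turing machine. Its time and space functions $T(n)$ and $S(n)$ are maxima over accepted inputs of length at most $n$, and equal $1$ if there are none. It need not halt on other inputs. The number of tapes does not affect $\log T$ or $S$ up to $\simeq$, so we take one tape.

**Theorem C.** *Let $G$ be finitely generated and let $f$ be nondecreasing.*

1. *$G$ embeds in a finitely presented group with $\mathrm{IDiam}\preceq f$ if and only if its word problem is accepted by a machine with $\log T\preceq f$.*
2. *$G$ embeds in a finitely presented group with $\mathrm{FL}\preceq f$ if and only if its word problem is accepted by a machine with $S\preceq f$.*

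*In both cases the embedding can be chosen undistorted.*

So polynomial diameter corresponds to EXPTIME, linear diameter to $\mathrm{DTIME}(2^{O(n)})$, and polynomial filling length to PSPACE.

Birget, Olshanskii, Rips and Sapir [BORS] proved that polynomial Dehn functions correspond in this way to NP. Olshanskii [Ol] proved the space embedding theorem for the smaller invariant $\mathrm{FFFL}$. Birget [Bi, §5] bounded the complexity of the word problem in terms of diameter and filling length, and conjectured part 2; see also [Ri, §2.5]. His formulation uses symmetric space, which equals deterministic space by Reingold's theorem [Re].

**Theorem D.** *Up to $\simeq$, the isodiametric functions of finitely presented groups are exactly the logarithms of time functions of machines. Their filling length functions are exactly the space functions of machines.*

For example, every nondecreasing $f(n)\ge n$ computable in time $2^{O(f(n))}$ is an isodiametric function: compute $f(n)$, wait $2^{f(n)}$ steps, and accept. Previously, Bridson [Br] realized $n^r$ for rational $r\geq1$. Sapir, Birget and Rips [SBR] realized $T^3$ for nondeterministic time functions $T$ with $T^4$ superadditive. Olshanskii [Ol] realized space functions as $\mathrm{FFFL}$.

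Sections 2–4 develop the tools, Section 5 proves Theorems A and B, and Sections 6–8 prove Theorems C and D.

## 2. Two costs of rewriting

Presentations have finitely many generators, but may have infinitely many relators. A word is *null* if it represents $1$. We write $|g|_B$ for word length in $B$, and $[g]$ for a chosen geodesic word. The notation $O(n)$ means at most $Cn+C$, where $C$ depends only on the fixed groups, maps and machines.

A *move* over $\langle X\mid R\rangle$ inserts or deletes a subword $xx^{-1}$ with $x\in X^{\pm1}$, or $\rho^{\pm1}$ with $\rho\in R$. Write $u\approx_r v$ if moves connect $u$ to $v$ through words of length at most $r$. We then say that $u\approx v$ *in space $r$*. Let $\mathrm{fl}(w)$ be the least $r$ with $w\approx_r1$.

Next define the subgroup
$$\Lambda_r=\langle u\rho u^{-1}:\rho\in R,\ |u|+|\rho|\le r\rangle\le F(X).$$
Write $u\equiv_r v$ if $uv^{-1}\in\Lambda_r$. Let $\mathrm{rad}(w)$ be the least $r$ with $w\in\Lambda_r$.

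For a finite presentation, maximizing $\mathrm{fl}$ over null words of length at most $n$ gives $\mathrm{FL}$ up to $\simeq$. Allowing cyclic permutations as well gives $\mathrm{FFL}$ [BR, §2]. Maximizing $\mathrm{rad}$ gives $\mathrm{IDiam}$ up to $\simeq$, by van Kampen's lemma ([GR, §1], [DR, §2.4]).

Both $\approx_r$ and $\equiv_r$ are symmetric and transitive, and the first implies the second. Moreover,
$$u\approx_rv\ \Rightarrow\ puq\approx_{r+|p|+|q|}pvq,\qquad u\equiv_rv\ \Rightarrow\ puq\equiv_{r+|p|}pvq. \tag{2}$$
The essential difference is that an arbitrarily long product of elements of $\Lambda_r$ still lies in $\Lambda_r$.

We use *cost* for either $\mathrm{fl}$ or $\mathrm{rad}$, fixed throughout an argument. A presentation is *linear* if $\mathrm{fl}(w)=O(|w|)$ for all null words. For instance, taking all reduced null words as relators gives a linear presentation of any finitely generated group.

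**Lemma 2.1.** *Let $\langle X\mid R\rangle$ be linear and $f$ nondecreasing. Suppose that, over a second presentation whose generators include $X$, every $\rho\in R$ has cost at most $f(|\rho|)$. Then every $R$-null word of length $n$ has cost at most $f(O(n))+O(n)$ over the second presentation.*

*Proof.* Simulate each move using (2), and use transitivity. ∎

**Lemma 2.2.** *The standard presentations of free and direct products of linearly presented groups are linear. If $B=\langle X\mid R\rangle$ is linear and $\Omega$ is a finite group, then $B\wr\Omega$ has a linear presentation with generators $X\sqcup(\Omega\setminus\{1\})$. Its relators are $R$, the multiplication table of $\Omega$, and $[x,\kappa x'\kappa^{-1}]$ for $x,x'\in X$ and $1\ne\kappa\in\Omega$.*

*Proof.* In a free product, repeatedly delete a null syllable. In a direct product, first sort the letters by factor. In the wreath product, rewrite the word as a product of conjugates $\kappa x^{\pm1}\kappa^{-1}$, and sort them by $\kappa$. ∎

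## 3. HNN extensions

Let $B$ be finitely generated. A generating set $Z$ of a subgroup $V\le B$ is *tame* if every $v\in V$ is a product of elements of $Z^{\pm1}$ all of whose partial products have length $O(|v|_B)$ in $B$. The set $Z$ may be infinite, and the number of factors is unrestricted. A finite generating set of an undistorted subgroup is tame.

**Lemma 3.1.** *Let $H=\langle B,t_j\mid t_j^{-1}vt_j=\theta_j(v),\ v\in V_j\rangle$ be an HNN extension with finitely many stable letters.*

(a) *$B$ is undistorted in $H$ if $|v|_B=O(|v|_H)$ on all the associated subgroups $V_j$ and $\theta_j(V_j)$. It is also undistorted if every $\theta_j$ preserves $B$-length.*

*Assume now that $B$ is undistorted.*

(b) *Let $Z_j$ be a tame generating set of $V_j$. Adding the $t_j$ and the relations $t_j^{-1}[z]t_j=[\theta_jz]$, for $z\in Z_j$, to a linear presentation of $B$ gives a linear presentation of $H$.*

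(c) *Let $B_0\le B$ contain all the associated subgroups. Then $H_0=\langle B_0,t_j\rangle$ is the corresponding HNN extension of $B_0$. If $H_0$ is finitely generated and $|b|_{H_0}=O(|b|_B)$ for $b\in B_0$, then $H_0$ is undistorted in $H$.*

*Proof.* (a) By Britton's lemma, a word representing an element of $B$ is a concatenation of letters of $B$ and subwords representing elements of associated subgroups. This gives the first assertion. Under the second hypothesis, replacing a pinch by a geodesic in $B$ shortens the word.

(b) Drop the index $j$. Write $v=z_1\cdots z_m$ as in the definition of tameness, with partial products $v_i$. Since $B$ is undistorted, all of $v_i,z_i,\theta v_i,\theta z_i$ have length $O(|v|_B)$. Put $W_i=t^{-1}[v_i]t[\theta v_i]^{-1}$. In space $O(|v|_B)$,
$$W_i\approx t^{-1}[v_{i-1}][z_i]\,t\,[\theta z_i]^{-1}[\theta v_{i-1}]^{-1}\approx W_{i-1}.$$
By transitivity $W_m\approx1$ in the same space.

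Now take a null word of length $n$ and repeatedly replace a pinch by a geodesic in $B$. Each resulting word arises from the original by replacing disjoint subwords by $B$-geodesics, so it has length $O(n)$. By the previous paragraph each replacement takes space $O(n)$. We end with a null word in $B$ of length $O(n)$.

(c) The first assertion is Britton's lemma. Pinch a geodesic $H$-word for $h\in H_0$ to a reduced sequence $b_0t_{j_1}^{\pm1}b_1\cdots t_{j_m}^{\pm1}b_m$. The $b_i$ are represented by disjoint subwords, so $m+\sum|b_i|_B=O(|h|_H)$. The element $h$ also has a reduced sequence with entries in $B_0$. Corresponding entries of the two sequences differ by left and right multiplication by elements of associated subgroups. Hence every $b_i$ lies in $B_0$, and the result follows. ∎

In (b), the geodesics may be replaced by any representatives whose lengths are linearly bounded in terms of the word length.

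We often use the following special case. Let $B=B_1\times B_2$ and $V_j\le B_1$. Let $\chi_j:V_j\to B_2$ be homomorphisms with $|\chi_j(v)|_{B_2}=O(|v|_{B_1})$. The *twisted extension of $B_1\times B_2$ by the $\chi_j$* is the HNN extension with
$$t_j^{-1}vt_j=v\,\chi_j(v)\qquad(v\in V_j).$$
Killing $B_2$ and the $t_j$ retracts it onto $B_1$. So $B$ is undistorted in it, by (a).

## 4. Good groups

Call a finitely generated group *good* if it is an undistorted subgroup of a group with a finite linear presentation. We first construct some good groups, and then show how to use their relations inside other groups.

Let $F$ be a finitely generated free group, possibly trivial. Put
$$I=F\times\mathbb Z^d,\qquad Q=\langle I,c\mid c(w,v)c^{-1}=(w,2v)\rangle=F\times(\mathbb Z[\tfrac12]^d\rtimes\mathbb Z).$$
For $g=(w,v)\in I$, put $\|g\|=|w|+\log_2(2+|v|_\infty)$.

**Lemma 4.1.** *The quantities $\|g\|$ and $|g|_Q+1$ agree up to bounded factors. The standard generating set of $I$ is tame in $Q$, and the standard finite presentation of $Q$ is linear.*

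*Proof.* For $v\in\mathbb Z^d$, let $v'$ be $v/2$ with each coordinate rounded towards zero. Define words representing $v$ by taking $u_0$ empty and $u_v=c\,u_{v'}c^{-1}[v-2v']$ for $v\neq 0$. Then $|u_v|=O(\|v\|)$. Conversely, a word of length $n$ representing $(w,v)$ has $|w|\le n$ and $|v|_\infty\le n2^n$. This proves the first assertion. Tameness follows by using geodesics of $I$.

For linearity we may assume $F=1$, by Lemma 2.2. Let $e$ be a generator of $\mathbb Z^d$ or its inverse. We claim that $u_ve\approx u_{v+e}$ in space $O(\|v\|)$. This is clear for $v=0$. Otherwise put $\delta=(v+e)'-v'\in\{0,e\}$. Rewriting a suffix of bounded length gives
$$u_ve\approx c\,(u_{v'}[\delta])\,c^{-1}[v+e-2(v+e)'].$$
The claim follows by induction on the number of binary digits of $|v|_\infty$, since each level adds a constant to the space.

Consequently $u_vu_y^{-1}\approx u_{v+e}u_{y+e}^{-1}$ in space $O(\|v\|+\|y\|)$. For $k\ge0$, the word $c^kec^{-k}$ is freely equal to $u_{-2^ke}^{-1}$. Iterating from $y=-2^ke$ to $y=0$ gives
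$$u_vc^ke\approx u_{v+2^ke}\,c^k\quad\text{in space }O(\|v\|+k).$$
Given a null word $w$ of length $n$, read $c^nw$ from left to right, keeping the part already read in the form $u_vc^k$. Here $0\le k\le2n$ and $|v|_\infty\le n4^n$. Thus $c^nw\approx c^n$, and hence $w\approx1$, in space $O(n)$. ∎

For a finite alphabet $A$, put
$$E=Q*F(A),\qquad a_g=[g]a[g]^{-1},\qquad N=\langle a_g:a\in A,\ g\in I\rangle\le E.$$
The group $N$ is the kernel of $I*F(A)\to I$, and is free on the $a_g$. The free product normal form of $\nu\in N$ is $g_0a_1^{\pm1}g_1\cdots a_m^{\pm1}g_m$, with $g_i\in I$ and $g_0\cdots g_m=1$. Hence $\nu=\prod_i(a_i)_{g_0\cdots g_{i-1}}^{\pm1}$, which shows:

> $(*)$ The reduced expression of $\nu$ in the basis has at most $|\nu|_E$ letters. Its partial products have length at most $2|\nu|_E$, and each $a_g$ occurring in it has $|g|_Q\le|\nu|_E$.

In particular the basis is tame. So, by Lemma 3.1, the infinite presentation
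$$D=\langle E,t\mid t^{-1}a_gt=a_g\ \ (a\in A,\ g\in I)\rangle$$
is linear.

**Lemma 4.2.** *The groups $D$ and $E*_NE$ are good.*

*Proof.* Let $E'=Q*\langle t\rangle$, with corresponding subgroup $N'$. Embed $I$ diagonally in $E\times E'$. Let $P$ be the HNN extension of $E\times E'$ in which a new letter $\hat c$ acts on this copy of $I$ by $(w,v)\mapsto(w,2v)$. Sending $\hat c$ to $(c,c)$ retracts $P$ onto its base. Thus $P$ has a finite linear presentation, by Lemmas 2.2, 3.1(b) and 4.1.

The subgroup $D_0=(N\times N')\rtimes I$ of $E\times E'$ has presentation $\langle I,A,t\mid[t,a_g]=1\ (a\in A,\ g\in I)\rangle$. Hence $\langle D_0,\hat c\rangle\cong D$. An element of $D_0$ has the form $(p,q)=(\nu g,\nu'g)$. In $D$ it equals $pg^{-1}q$, where we use the natural maps $E,E'\to D$. Its $D$-length is therefore at most $2|p|_E+|q|_{E'}$. By Lemma 3.1(c), $D$ is undistorted in $P$.

Map $E*_NE$ to $D$ by sending its two factors to $E$ and $t^{-1}Et$. The composite with $D\to D/\langle\!\langle t^2\rangle\!\rangle=(E*_NE)\rtimes\mathbb Z/2$ is an inclusion of index two. So $E*_NE$ is an undistorted subgroup of $D$. ∎

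The next construction is a quantitative form of Higman's rope trick [Hi]. Its data are:

- a group $\Gamma$ with a finite generating set $X_\Gamma$ and a finite set $R_0$ of null words;
- a good group $U$, undistorted in a group $P$ with a finite linear presentation;
- finitely many homomorphisms $\varphi_j:U\to\Gamma$.

Choose a word $\varphi_j(y)$ for each generator $y$ of $U$, and extend $\varphi_j$ to words by substitution. Let $H$ be the twisted extension of $P\times\Gamma$ by the $\varphi_j$, with stable letters $s_j$.

Let $\mathcal H$ be the **finite** presentation on the generators of $P$, the set $X_\Gamma$ and the $s_j$, with the following relations: those of $P$; the set $R_0$; the commutators of the generators of $P$ with $X_\Gamma$; and $s_j^{-1}[y]s_j=[y]\varphi_j(y)$ for the generators $y$ of $U$, with $[y]$ taken in $P$.

**Proposition 4.3.** *The group $\Gamma$ is undistorted in $H$, and the following hold over $\mathcal H$.*

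(a) *If $u$ is a null word of $U$, then $\mathrm{fl}(\varphi_j(u))=O(|u|)$.*

(b) *Suppose all null words of $\Gamma$ of length $n$ have cost at most $f(n)$, with $f$ nondecreasing. Then $\mathcal H$ presents $H$, and the corresponding filling function ($\mathrm{FL}$ or $\mathrm{IDiam}$) is $\preceq f$.*

(c) *Suppose a word $w$ in $X_\Gamma$ has a van Kampen diagram of intrinsic diameter $r$. Then $w$ lies in the normal closure in $F(X_\Gamma)$ of $R_0$ and the words $\varphi_j(u)$, where $u$ is null in $U$ and $|u|=O(r)$.*

*Proof.* The base of a twisted extension is undistorted.

(a) Rewrite $u$ letter by letter as a word $\hat u$ in the generators of $P$. Then $\hat u\approx1$ in space $O(|u|)$. So, in space $O(|u|)$,
$$1\approx s_j^{-1}\hat us_j\approx\hat u\,\varphi_j(u)\approx\varphi_j(u).$$

(b) Adding all null words of $\Gamma$ to $\mathcal H$ gives a linear presentation of $H$, by Lemmas 2.2 and 3.1(b). Apply Lemma 2.1.

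(c) No $s_j$ occurs on the boundary, so the cells containing these letters form annuli. The outer side of an outermost annulus reads $\hat u$, possibly interleaved with $\varphi_j(u)$, for some word $u$ in the generators of $U$. Delete the outermost annuli and everything they enclose, and then kill the generators of $P$. This exhibits $w$ as a consequence of $R_0$ and these words $\varphi_j(u)$.

Killing $X_\Gamma$ and the $s_j$ maps the group presented by $\mathcal H$ to $P$. So each such $u$ is null, and its prefixes have $P$-length at most $r$. They therefore have $U$-length $O(r)$. Inserting geodesics to these prefixes writes $u$ freely as a product of null words of length $O(r)$. ∎

## 5. Proofs of Theorems A and B

Take $I=\langle b\rangle\cong\mathbb Z$ and $A=\{a\}$. Put
$$a_i=[b^i]a[b^i]^{-1},\qquad x_i=t^{-1}a_ita_i^{-1}\qquad(i\in\mathbb Z).$$
The length of $x_i$ is comparable to $\log(2+|i|)$, and $|x_{2^n}|\le8n+8$. By Section 4,
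$$D=\langle a,b,c,t\mid cbc^{-1}=b^2,\ x_i=1\ (i\in\mathbb Z)\rangle$$
is good and this presentation is linear. Let $\sigma$ be the automorphism that sends $a$ to $bab^{-1}$ and fixes $b,c,t$.

### Proof of Theorem A

Let $\Gamma=D\times D\times D$. Write $x_i,y_i,z_i$ for the copies of the word $x_i$ in the three factors. Let $R_0$ consist of the three copies of $cbc^{-1}b^{-2}$, the commutators between generators of different factors, and the two words $x_0,x_1$. Apply Proposition 4.3 with $U=D$ and
$$\varphi_1(u)=(u,u,1),\qquad\varphi_2(u)=(u,1,u),\qquad\varphi_3(u)=(\sigma^2u,\sigma u,u).$$
With $P$ as in Lemma 4.2, this gives an explicit finite presentation $\mathcal H$ on 22 generators.

**The diameter is linear.** Apply Proposition 4.3(a) to the null word $x_i$ of $D$. Sort the resulting words by factor, and use Lemma 4.1 to replace $[b^i]b^k$ by $[b^{i+k}]$. For $r=O(\log(2+m))$ we obtain
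$$x_iy_i,\quad x_iz_i,\quad x_{i+2}\,y_{i+1}\,z_i\ \in\Lambda_r\qquad(|i|\le m).$$
Also $x_0,x_1\in\Lambda_r$.

Now use that $\Lambda_r$ is a subgroup. If it contains $x_i$ and $x_{i+1}$, then it contains $z_i$ and $y_{i+1}$, and hence $x_{i+2}$. If it contains $x_{i+2}$ and $x_{i+1}$, then it contains $y_{i+1}$, hence $z_i$, and hence $x_i$. By induction in both directions, $x_i,y_i,z_i\in\Lambda_r$ for all $|i|\le m$.

Thus every relator $\rho$ in the linear presentation of $\Gamma$ has $\mathrm{rad}(\rho)=O(|\rho|)$ over $\mathcal H$. By Lemma 2.1 and Proposition 4.3(b), $\mathcal H$ presents $H$ and $\mathrm{IDiam}(n)\simeq n$.

**The area is doubly exponential.** We use a central extension, as in [BMS]. Let $\mathrm{fib}(i)$, for $i\in\mathbb Z$, be the Fibonacci numbers, with $\mathrm{fib}(0)=0$ and $\mathrm{fib}(1)=1$. Since the $a_i$ are a free basis of $N$, we can form the HNN extension
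$$\tilde D=\langle E\times\langle\zeta\rangle,\ t\mid t^{-1}\zeta t=\zeta,\ \ t^{-1}a_it=a_i\zeta^{\mathrm{fib}(i)}\ (i\in\mathbb Z)\rangle.$$
Here $\zeta$ is central of infinite order. Let $\tilde\Gamma$ be the quotient of $\tilde D^3$ by the central subgroup $\langle(\zeta,\zeta,1),(\zeta,1,\zeta)\rangle$. The image of $(\zeta,1,1)$, again called $\zeta$, has infinite order. In $\tilde\Gamma$,
$$x_i=\zeta^{\mathrm{fib}(i)},\qquad y_i=z_i=\zeta^{-\mathrm{fib}(i)}.$$
So $x_iy_i=x_iz_i=x_{i+2}y_{i+1}z_i=1$. Hence the word substitutions $\varphi_j$ define homomorphisms $\tilde\varphi_j:D\to\tilde\Gamma$.

Form the HNN extension $\tilde H$ of $P\times\tilde\Gamma$ with
$$s_j^{-1}(u\zeta^k)s_j=u\,\tilde\varphi_j(u)\,\zeta^k\qquad(u\in D\le P,\ k\in\mathbb Z).$$
In $\tilde H$, the element $\zeta$ is central of infinite order. Every relator of $\mathcal H$ is trivial there except $x_1$, which equals $\zeta$. Therefore any expression of $x_{2^n}$ as a product of conjugates of relators and their inverses has at least $\mathrm{fib}(2^n)$ factors. That is,
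$$\mathrm{Area}(8n+8)\ge\mathrm{fib}(2^n).$$
Together with the linear bound on diameter, (1) now gives all the remaining assertions. ∎

### Proof of Theorem B

Conjugating $x_0$ by powers of $h$ gives all the $x_i$. So $J=D\rtimes_\sigma\langle h\rangle$.

**Lower bound.** Suppose $x_j\in\Lambda_r$. Map the free group on the five generators to $F(a,b,c,t)\rtimes_\sigma\langle h\rangle$. Each generator of $\Lambda_r$ becomes trivial, or becomes an $F(a,b,c,t)$-conjugate of $cbc^{-1}b^{-2}$ or of $\sigma^k(x_0)^{\pm1}$ with $|k|\le r$. Hence $x_j=1$ in
$$\langle E,t\mid[t,a_k]=1\ (|k|\le r)\rangle.$$
By Britton's lemma $|j|\le r$. Thus $\mathrm{rad}(x_{2^n})\ge2^n$.

**Upper bound.** As in the cylinder example of [BR], we slide the whole loop. For a word $w$ in $a,b,c,t$, let $w^{(i)}$ result from substituting $a_i$ for $a$. By Lemma 4.1, $hw^{(i)}h^{-1}\approx w^{(i+1)}$ in space $O(|w|\log(2+|i|))$. When cyclic permutations are allowed, conjugating the whole word by $h$ uses only two extra letters. So we may pass between $w$ and $w^{(i)}$ within that space bound.

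Take a null word of length $n$. Move the letters $h^{\pm1}$ to the right, shortening the resulting powers of $b$ as they appear. In space $m=O(n\log n)$ this gives a null word of $D$ of length at most $m$. Over the linear presentation of $D$, that word can be reduced to $1$ through words of length $O(m)$. Every relator $x_i$ used has $\log(2+|i|)=O(m)$.

Simulate each move between $px_i^{\pm1}q$ and $pq$ by
$$px_i^{\pm1}q\ \longleftrightarrow\ (px_i^{\pm1}q)^{(-i)}\ \approx\ (pq)^{(-i)}\ \longleftrightarrow\ pq.$$
The middle step uses $[b^i][b^{-i}]\approx1$ and the relation $[t,a]=1$. All of this takes space $O(m^2)$. ∎

## 6. Computations as affine recurrences

Fix a machine $\mathcal M$ with input alphabet $Y^{\pm1}$. We treat a *time case* and a *space case* together. For an accepted word $w$, define its weight by
$$\omega(w)=|w|+1+\log_2\mathrm{time}(w)\qquad\text{or}\qquad\omega(w)=|w|+1+\mathrm{space}(w),$$
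respectively. From now on $F=F(Y)$ and $I=F\times\mathbb Z^2$. We identify elements of $F$ with reduced words.

An *array* is a function $I\to\{0,1\}$. A *rule* among arrays is an identity
$$a(\lambda(g)\gamma)=\Phi\big(a'(\mu(g)\gamma'),\,a''(\mu(g)\gamma')\big)\qquad\text{for all }g\in I. \tag{3}$$
Here $\gamma,\gamma'\in I$, and $\Phi$ is a Boolean function. Each of $\lambda,\mu$ is an endomorphism of $I$ that is trivial or the identity on $F$, and acts by a diagonal integer matrix on $\mathbb Z^2$. We call $g$ the *parameter*. A rule is *simple* if $\Phi$ is constant or is the first projection.

**Lemma 6.1.** *There are a finite set $A$ of arrays, containing an array $\mathrm{acc}$, and finitely many rules with the following properties.*

(i) *Each value $a(g)$ is computed by a finite tree of applications of rules, each evaluating a left side from the arguments on which its right side depends. All parameters in the tree have norm $O(\|g\|)$.*

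(ii) *If $g=(w,i,j)$ and $\mathrm{acc}(g)=1$, then $\mathcal M$ accepts $w$ and $\omega(w)=O(\|g\|)$.*

(iii) *If $\mathcal M$ accepts $w\in F$, then $\mathrm{acc}(g)=1$ for some $g=(w,i,j)$ with $\|g\|=O(\omega(w))$.*

(iv) *In the space case all rules are simple.*

*Proof.* **An auxiliary machine.** We use an alternating machine whose tape symbols are the digits $0,\dots,k-1$, for a large fixed $k$. Call $0$ and $k-1$ *walls*, and identify $Y^{\pm1}$ with some of the other digits. Every integer, positive or negative, has a $k$-adic expansion that eventually consists of walls.

The head sits between two cells. A configuration is a triple $(q,i,j)$, where $q$ is the state and $i,j\in\mathbb Z$ encode the left and right halves of the tape, with least significant digits next to the head.

States are accepting, rejecting, branching or ordinary. A branching state has two successor states and a label AND or OR. In an ordinary state, the machine reads the two adjacent digits and changes state. It may also step across an adjacent non-wall digit, replacing it by a non-wall digit. So it stays in the *workspace* between the nearest walls. Let $m$ be the number of cells in the workspace.

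Started in state $q_0$, with $w$ followed by a wall on its right, the machine first blanks the workspace on its left. It then runs the following procedure, rejecting on any branch that runs out of room.

- In the space case it simulates $\mathcal M$, without branching.
- In the time case it uses the simulation of Chandra, Kozen and Stockmeyer [CKS]. It guesses, in binary, a time and a cell at which $\mathcal M$ is in its accepting state. To verify a claim about a cell at a positive time, it guesses consistent contents of the three relevant cells one step earlier, and universally verifies these three claims. Claims about time zero are checked against $w$.

We also need termination from *every* configuration, including malformed ones. For this, implement the procedure by sweeps. After the initial phase, which is never re-entered, the head shuttles from wall to wall. Each round trip performs one step of the procedure, with simulated head positions marked on the tape and any branching done at the left wall. Each round trip also increments a binary counter on a separate track, and overflow causes rejection. Whatever the tape contains, sweeps end at walls and the counter cannot increase forever. So all computation paths are finite, and each configuration has a value in $\{0,1\}$.

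An initial configuration has value $1$ only if $\mathcal M$ accepts $w$ and $\omega(w)=O(m)$. Conversely, suppose $\mathcal M$ accepts $w$ and $m\ge C\omega(w)$, with $C$ large. The counter starts at zero, and the branches needed for acceptance fit in the workspace and finish before it overflows. So the value is $1$.

**Rules for the machine.** For each state $q$, let the array $q(w,i,j)$ be the value of the configuration $(q,i,j)$. Halting states give constant rules, and branching states give AND or OR rules. An ordinary state gives one simple rule for each pair of digits $\alpha,\beta$. For example, a step to the right that writes $\beta'$ gives
$$q(w,\,ki+\alpha,\,kj+\beta)=q'(w,\,k^2i+k\alpha+\beta',\,j).$$
For $g=(w,i,j)$, the workspace has $O(\|g\|)$ cells, and the tape outside it never changes. This proves (i) for these arrays.

**Rules for the input.** Let $j$ have digits $(d_0,d_1,\dots)$. For $y\in Y^{\pm1}$ define
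$$y\cdot j=\begin{cases}(y,d_0,d_1,\dots)&\text{if }d_0\ne y^{-1},\\(d_1,d_2,\dots)&\text{if }d_0=y^{-1},\ d_1\ne y,\\(y,y^{-1},d_2,\dots)&\text{if }d_0=y^{-1},\ d_1=y.\end{cases}$$
The maps for $y$ and $y^{-1}$ are mutually inverse, so this defines an action of $F$ on $\mathbb Z$. The digits of $w\cdot0$ are the letters of $w$ followed by zeros. Put
$$\mathrm{in}(w,i,j)=q_0(1,i,w\cdot j),\qquad\mathrm{acc}(w,i,j)=\mathrm{in}(w,i,0).$$
The second equation is a simple rule, and so is $\mathrm{in}(1,i,j)=q_0(1,i,j)$.

For $0\le\varepsilon<k^2$ we have $y\cdot(k^2j+\varepsilon)=k^pj+\varepsilon'$, where $p\in\{1,2,3\}$ and $\varepsilon'$ depend only on $y$ and $\varepsilon$. This gives the simple rules
$$\mathrm{in}(wy,\,i,\,k^2j+\varepsilon)=\mathrm{in}(w,\,i,\,k^pj+\varepsilon').$$
They remove the letters of $w$ one at a time, each step adding at most one digit to the last coordinate. This proves (i). Properties (ii)–(iv) follow from those of the auxiliary machine. ∎

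## 7. The embedding

Suppose $\mathcal M$ accepts exactly the null words of $G=\langle Y\rangle$. Let $f(n)$ be the maximum of $n$ and the weights of the accepted words of length at most $n$. Put
$$G_\rho=\langle Y\mid w=1\text{ for all accepted }w\text{ with }\omega(w)\le\rho\rangle.$$

**Theorem 7.1.** *There is a finitely presented group $H$, with $Y$ among its generators, that contains $G$ undistorted and has the following properties.*

(a) *$\mathrm{IDiam}\preceq f$ in the time case, and $\mathrm{FL}\preceq f$ in the space case.*

(b) *If a word in $Y$ has a diagram of intrinsic diameter $r$, then it is trivial in $G_{C(r+1)}$.*

Cost now means $\mathrm{rad}$ in the time case and $\mathrm{fl}$ in the space case. We will represent each array value by a short word whose value lies in a finite group. The rules will follow from relations of a good group.

### The target group

Let $\Omega$ be the alternating group of degree five, and fix $1\ne\tau\in\Omega$. Encode a bit $\epsilon$ by $\tau^\epsilon$. By Maurer and Rhodes [MR], every function $\Omega^2\to\Omega$ is given by a word in two variables with constants from $\Omega$. (This use of $\Omega$ is in the spirit of Barrington [Ba].) For each rule choose such a word $W$ computing $\Phi$. Since $\Omega$ is finite, we may take $W$ positive. For a simple rule, take $W$ to be a constant or a single variable.

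Put
$$M_0=\langle G\times G,\,p,\,p'\mid p^{-1}(g,1)p=(g,g),\ \ p'^{-1}(g,1)p'=(1,g)\rangle,\qquad M=M_0\wr\Omega.$$
For a word $w$ in $Y$, write $w_1,w_2$ for its copies in the two factors of $G\times G$. We identify $G$ with the first factor. Let $X$ be the generating set of $M$ consisting of the two copies of $Y$, the letters $p,p'$, and $\Omega\setminus\{1\}$.

Both isomorphisms defining $M_0$ preserve length with respect to the generators $(y,1),(1,y),(y,y)$, and the associated subgroups are undistorted. By Lemmas 3.1 and 2.2, $G$ is undistorted in $M$. Also $M$ has a linear presentation whose relators are a finite set $R_M$, together with $w_1,w_2$ for all reduced null words $w$ of $G$.

### Rules as pairs of homomorphisms

Let $\hat X$ be a copy of $X$. Form $E=Q*F(A\sqcup\hat X)$ and its subgroup $N$ as in Section 4. Put
$$K=(Q\times F(X))*F(A),\qquad N_K=\langle X,\ a_g:a\in A,\ g\in I\rangle\le K.$$
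The group $N_K$ is the kernel of $(I\times F(X))*F(A)\to I$. It is free on the displayed generators, and $(*)$ holds for it with $K$ in place of $E$, by the same proof. Define
$$\chi:N_K\to M,\qquad\chi(x)=x,\quad\chi(a_g)=\tau^{a(g)}.$$
By $(*)$, we have $|\chi(\nu)|_M\le|\nu|_K$.

Let $\iota_0:E\to K$ fix $Q$ and $A$ and remove hats. Every $\nu\in N_K$ has a preimage $\hat\nu\in N$ with $|\hat\nu|_E\le|\nu|_K$. To obtain it, write each $(Q\times F(X))$-syllable of $\nu$ with its $Q$-part first, and add hats.

We now define finitely many pairs of homomorphisms $\iota_j,\iota'_j:E\to K$, indexed by $j\ge1$. Fix a letter $e\in A$. All of these homomorphisms kill the other letters of $A\sqcup\hat X$.

- *One pair for each rule (3).* Extend $\lambda,\mu$ to $Q$ by fixing $c$, and let these be the restrictions of $\iota_j,\iota_j'$ to $Q$. Put $\iota_j(e)=a_\gamma$ and $\iota'_j(e)=W(a'_{\gamma'},a''_{\gamma'})$. Since $X$ commutes with $Q$ in $K$,
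$$\iota_j(e_g)=a_{\lambda(g)\gamma},\qquad\iota'_j(e_g)=W(a'_{\mu(g)\gamma'},a''_{\mu(g)\gamma'}).$$
- *One output pair.* Both maps send $e$ to $\mathrm{acc}$. For $u\in Q$ with $F$-coordinate $w$, put $\iota_j(u)=u$ and $\iota'_j(u)=uw_1$. For $g\in I$ with $F$-coordinate $w$, this gives
$$\iota_j(e_g)=\mathrm{acc}_g,\qquad\iota'_j(e_g)=w_1\,\mathrm{acc}_g\,w_1^{-1}.$$

All these maps send $N$ into $N_K$, and
$$\chi\iota_j=\chi\iota'_j\quad\text{on }N. \tag{4}$$
For the pair attached to a rule, this is the rule itself. For the output pair, either $\chi(\mathrm{acc}_g)=1$, or $w_1=1$ in $M$ by Lemma 6.1(ii).

### The good group

Let $U'$ be the twisted extension of $E\times K$ by the restrictions to $N$ of $\iota_0,\iota_j,\iota'_j$, with stable letters $t_0,t_j,t'_j$. Let $U\le U'$ be generated by $E\times N_K$ and the stable letters. For $\nu\in N_K$, the word
$$\xi(\nu)=[\hat\nu]^{-1}t_0^{-1}[\hat\nu]\,t_0$$
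represents $\nu$ and has length at most $2|\nu|_K+2$. So the generators of $E$ and the stable letters generate $U$. We use this finite generating set.

**Lemma 7.2.** *$U$ is good.*

*Proof.* By Lemma 3.1(c), $U$ is undistorted in $U'$. It suffices to prove that $U'$ is good.

Let $t$ be a stable letter, with corresponding map $\iota$. The homomorphisms $E\to U'$ given by $u\mapsto t^{-1}ut$ and $u\mapsto u\,\iota(u)$ agree on $N$. They therefore define a homomorphism from the good group $E*_NE$ to $U'$. Apply Proposition 4.3 to these homomorphisms, taking for $R_0$ the relators of the finite linear presentation of $E\times K$.

For each basis element $z$ of $N$, part (a) shows that the relation $t^{-1}zt=z\,\iota(z)$ has filling length $O(|z|_E)$. These relations and $R_0$ form a linear presentation of $U'$, by Lemma 3.1(b). Lemma 2.1 and Proposition 4.3(b) now embed $U'$, undistorted, in a group with a finite linear presentation. ∎

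### Proof of Theorem 7.1(a)

Let $\Gamma$ be the twisted extension of $E\times M$ by the maps $\chi\iota_j:N\to M$, with stable letters $t_j$, for $j\ge0$. The group $U$ is an HNN extension of $E\times N_K$. By (4), the map $\mathrm{id}\times\chi$ extends to a homomorphism $\varphi:U\to\Gamma$ sending both $t_j$ and $t'_j$ to $t_j$. On words, $\varphi$ just removes the primes from stable letters. In $\Gamma$, the word $\xi(\nu)$ represents $\chi(\nu)$.

Let $R_0$ consist of the relators of $E$, the set $R_M$, the commutators between generators of $E$ and of $M$, and the relations $\xi(x)=x$ for $x\in X$. Apply Proposition 4.3 to $\varphi$ and $R_0$, obtaining $H$ and $\mathcal H$. Each inclusion $G\le M\le\Gamma\le H$ is undistorted.

We work over $\mathcal H$. Applying Proposition 4.3(a) to relations of $U$ gives the following, each in space linear in the lengths of the elements involved:
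$$\xi(\nu\nu'^{\pm1})\approx\xi(\nu)\xi(\nu')^{\pm1}\qquad(\nu,\nu'\in N_K), \tag{5}$$
$$t_j^{-1}[\nu]t_j\approx[\nu]\,\xi(\iota_j\nu)\qquad(\nu\in N,\ j\ge0). \tag{6}$$
Since $\varphi(t'_j)=t_j$, relation (6) also holds with $\iota'_j$ in place of $\iota_j$. Hence, in space $O(|\nu|_E)$,
$$\xi(\iota_j\nu)\approx\xi(\iota'_j\nu)\qquad(\nu\in N,\ j\ge1). \tag{7}$$

**Step 1: the relation $\xi(a_g)=\tau^{a(g)}$ has cost $O(\|g\|)$.**

Take the tree from Lemma 6.1(i). By (5), (7) and $R_0$, there is a single $r=O(\|g\|)$, with $r\ge3$, such that each application of a rule in the tree gives
$$\xi(\text{left side})\approx_{r-1}W\big(\xi(\text{first argument}),\xi(\text{second argument})\big). \tag{8}$$
In the space case, $W$ is a single variable or a constant. Transitivity of $\approx_r$ then finishes the proof.

In the time case, we show by induction up the tree that each entry $b_h$ occurring in it satisfies
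$$\kappa\,\xi(b_h)\equiv_r[\kappa\tau^{b(h)}]\qquad\text{for every }\kappa\in\Omega.$$
Here each element of $\Omega$ is written as a single letter, or as the empty word.

Multiply (8) on the left by $\kappa$, and read $\kappa W$ from left to right. A constant is absorbed into the initial letter by the multiplication table. An argument is absorbed by the induction hypothesis. Every replacement occurs at the very beginning of the word, so by (2) it does not increase $r$. This completes the induction.

**Step 2: evaluating arbitrary elements.** Let $\nu\in N_K$. At cost $O(|\nu|_K)$, we can convert $\xi(\nu)$ to the word in $X$ obtained by applying $\chi$ to each letter of the reduced basis expression of $\nu$. Indeed, use (5) to split off the last basis letter, evaluate it by Step 1 or by $R_0$, and repeat. All words involved have length $O(|\nu|_K)$, by $(*)$.

**Step 3: if $w$ is reduced and null in $G$, then $w_1$ and $w_2$ have cost $O(\omega(w))$.**

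Choose $g$ as in Lemma 6.1(iii). Apply (7) to $e_g$ and the output pair, and then apply Step 2. This gives $\tau=w_1\tau w_1^{-1}$, and hence $w_1=\tau^{-1}w_1\tau$, at cost $O(\omega(w))$.

The word $\tau^{-1}w_1\tau$ commutes with $p$ in space $O(|w|)$, by the wreath product relations. So, at cost $O(\omega(w))$, we obtain in turn
$$w_1=p^{-1}w_1p=w_1w_2,\qquad w_2=1,\qquad w_1=p'w_2p'^{-1}=1.$$

**Conclusion.** By Step 3 and Lemma 2.1, null words of $E\times M$ have cost $\preceq f$ as a function of their length. By (6) and Step 2, the same holds for the relations $t_j^{-1}[z]t_j=[z\,\chi\iota_j(z)]$, where $z$ is a basis element of $N$. By Lemmas 3.1(b) and 2.1, it then holds for all null words of $\Gamma$. Proposition 4.3(b) shows that $\mathcal H$ presents $H$ and proves (a). ∎

### Proof of Theorem 7.1(b)

Suppose $w_1$ has a diagram of diameter $r$. By Proposition 4.3(c), it is a consequence of $R_0$ and words $\varphi(u)$, where $u$ is null in $U$ and $|u|\le\ell=O(r)$.

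Put $\rho=C(\ell+1)$, with $C$ large. Construct $\bar M,\bar\chi,\bar\Gamma$ just as $M,\chi,\Gamma$, using the same arrays but with $G_\rho$ in place of $G$. Then $G_\rho\le\bar\Gamma$, and $R_0$ holds in $\bar\Gamma$. For pairs attached to rules, (4) still holds for $\bar\chi$. For the output pair, it holds on every $\nu\in N$ with $|\nu|_E\le\ell$, by $(*)$ and Lemma 6.1(ii).

A null word $u$ of $U$ with $|u|\le\ell$ reduces to the identity of $E\times N_K$ by pinches. Each pinch uses a relation $t^{-1}\nu t=\nu\,\iota(\nu)$ in which $\nu$ is the image of a subword of $u$ under the retraction $U\to E$. Thus $|\nu|_E\le\ell$. Each pinch therefore remains valid in $\bar\Gamma$ after applying $\mathrm{id}\times\bar\chi$ and removing primes.

So $\varphi(u)=1$ in $\bar\Gamma$. It follows that $w_1=1$ in $\bar\Gamma$, and hence $w=1$ in $G_\rho$. ∎

## 8. Proofs of Theorems C and D

**Lemma 8.1.** *The word problem of a finitely presented group is accepted by a machine with $\log T\simeq\mathrm{IDiam}$, and by a machine with $S\simeq\mathrm{FL}$.*

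*Proof.* (Compare [Bi, §5].) The first machine tests whether $w\in\Lambda_r$, for $r=1,2,\dots$, and spends at least $2^r$ steps on stage $r$. The generators of $\Lambda_r$ have total length $2^{O(r)}$. So Stallings folding [St] performs the test in time polynomial in $|w|$ and $2^r$.

The second machine tests whether $w\approx_r1$, for $r=|w|,|w|+1,\dots$, and uses at least $r$ cells at stage $r$. This is a connectivity question in an undirected graph with $2^{O(r)}$ vertices, whose adjacency can be tested in space $O(r)$. Undirected connectivity is decidable in logarithmic space [Re], so space $O(r)$ suffices. ∎

**Proof of Theorem C.** Theorem 7.1(a) supplies the embeddings. For the converses, rewrite the input in the generators of the finitely presented overgroup and apply Lemma 8.1. ∎

**Proof of Theorem D.** Lemma 8.1 gives one inclusion in each case. For the other, let $\mathcal M_0$ be any machine. Let it accept $\mathcal L\subseteq\Sigma^*$, with weight $\omega_0$ defined as in Section 6. Let $f_0$ be its function $\log T$ or $S$, according to the case. Put $\mathcal L_\rho=\{v\in\mathcal L:\omega_0(v)\le\rho\}$.

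For $\mathcal L'\subseteq\Sigma^*$, define
$$G(\mathcal L')=\langle\Sigma,\alpha,\beta\mid[\alpha,v\beta v^{-1}]=1\ \ (v\in\mathcal L')\rangle.$$
This is a semidirect product of a right-angled Artin group with $F(\Sigma)$. The Artin generators are $g\alpha g^{-1}$ and $h\beta h^{-1}$, for $g,h\in F(\Sigma)$, and these two commute exactly when $g^{-1}h\in\mathcal L'$. In particular, $[\alpha,v\beta v^{-1}]=1$ if and only if $v\in\mathcal L'$.

To test a word of length $n$, first check that its image in $F(\Sigma)$ is trivial. Then repeatedly cancel pairs of inverse Artin generators separated only by generators commuting with them, recording cancellations by marks on the input. This takes polynomial time and linear space, apart from queries to $\mathcal L'$ about words of length at most $n$.

Let $\mathcal M$ test its input for triviality in $G(\mathcal L_\rho)$, for $\rho=1,2,\dots$, and accept at the first success. A clocked simulation of $\mathcal M_0$ answers each query in time $2^{O(\rho+n)}$ in the time case, and in space $O(\rho+n)$ in the space case. Pad stage $\rho$ so that it uses at least $2^\rho$ steps, or at least $\rho$ cells, respectively.

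Then $\mathcal M$ accepts the word problem of $G=G(\mathcal L)$, and the function $f$ of Section 7 satisfies $f\preceq f_0$. By the padding, every word accepted with weight at most $\rho$ is trivial in $G(\mathcal L_\rho)$. Hence $G_\rho$ maps naturally onto $G(\mathcal L_\rho)$.

Let $H$ be given by Theorem 7.1. Part (a) is the required upper bound. Now let $v\in\mathcal L$, and suppose the word $[\alpha,v\beta v^{-1}]$, of length $4|v|+4$, has a diagram of diameter $r$. Part (b) gives $v\in\mathcal L_{C(r+1)}$, that is, $\omega_0(v)\le C(r+1)$. Therefore
$$f_0\preceq\mathrm{IDiam}_H\preceq\mathrm{FL}_H,$$
which is the required lower bound in both cases. ∎

**Corollary 8.2.** *There is a finitely presented group with linear isodiametric function and EXPTIME-complete word problem.*

*Proof.* By padding, there is an EXPTIME-complete language $\mathcal L$ in $\mathrm{DTIME}(2^{O(n)})$. The group $H$ just constructed for it has linear isodiametric function. The map $v\mapsto[\alpha,v\beta v^{-1}]$ reduces $\mathcal L$ to its word problem, which lies in EXPTIME by Lemma 8.1. ∎
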